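\documentclass[leqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\R{{\mathbb R}}\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}\def\T{{\mathbb T}}
\def\F{\mathcal F}\def\J{\mathcal J}\def\O{\mathcal O}
\def\d{\partial}\def\eps{\varepsilon}\def\om{\omega}
\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Density of solutions of periodic NLS]{Every curve is a limit of
solutions of the periodic cubic NLS equation in negative Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $d\ge2$, $s<0$ and $T>0$, the smooth solutions of the cubic
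nonlinear Schr\"odinger equation on $\T^d$ are dense in $C([0,T];H^s)$. The same
is true for the renormalized equation, and the range of $s$ is optimal. For the
completely integrable defocusing equation on the circle, we obtain the result for
$s<-4/5$. As a consequence, the solutions issued from the Fourier truncations of a
generic datum accumulate at every continuous curve starting from this datum.
\end{abstract}
\maketitle

\section{Introduction}

\noindent We study the cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{eq:nls}
 i\d_t\psi+\Delta\psi=\mu|\psi|^2\psi,\qquad x\in\T^d,
\end{equation}
and its renormalized version
\begin{equation}\label{eq:ren}
 i\d_tu+\Delta u=\mu\big(|u|^2-2M(u)\big)u,\qquad x\in\T^d .
\end{equation}
Here $\T=\R/2\pi\Z$, $\mu\in\{1,-1\}$, and the mass
$M(u)=\sum_k|\hat u(k)|^2$ is the mean value of $|u|^2$. The mass is conserved,
and smooth solutions of the two equations correspond to each other through
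\begin{equation}\label{eq:gauge}
 \psi=e^{-2i\mu Mt}u .
\end{equation}
We write $\F L^{s,p}$ for the space with norm
$\|\langle k\rangle^s\hat f(k)\|_{\ell^p(\Z^d)}$, so that $H^s=\F L^{s,2}$.

Carles and Kappeler \cite{CK} showed that both equations exhibit norm inflation
with infinite loss of regularity, for $s<0$ if $d\ge2$ and for $s<-2/3$ if $d=1$.
So in these spaces the data do not control the size of the solution. One may still
ask whether the equation imposes some constraint on its solutions at this
regularity, and in particular on the limits of those sequences of solutions which
do converge. Our main result is that it imposes none.

\begin{theorem}\label{theo:main}
Let $T>0$ and $1\le p<\infty$. Assume one of the following:\\
$(i)$ $d\ge2$, $\mu=\pm1$ and $s<0$;\\
$(ii)$ $d=1$, $\mu=1$ and $s<-4/5$.\\
Then for every $\gamma\in C([0,T];\F L^{s,p})$ there are solutions
$\psi_n\in C^\infty([0,T]\times\T^d)$ of \eqref{eq:nls} such that
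\[
 \sup_{0\le t\le T}\|\psi_n(t)-\gamma(t)\|_{\F L^{s,p}}\longrightarrow0 .
\]
The data $\psi_n(0)$ may be taken to be trigonometric polynomials. The same
statements hold for \eqref{eq:ren}.
\end{theorem}

\noindent In the two corollaries, $d,\mu,s$ are as in Theorem~\ref{theo:main}, and
the equation is either \eqref{eq:nls} or \eqref{eq:ren}.

\begin{corollary}\label{cor:two}
For all $u_0,u_1\in H^s$ and every $t>0$, there are smooth solutions with
$\psi_n(0)\to u_0$ and $\psi_n(t)\to u_1$ in $H^s$. In particular, a continuous
function $H^s\to\R$ which is nonincreasing along smooth solutions is constant.
\end{corollary}

\begin{corollary}\label{cor:generic}
Let $P_N$ be the projection on the frequencies $|k|\le N$. For $u_0$ in a dense
$G_\delta$ subset of $H^s$, the following holds. For every $T>0$ and every
$\gamma\in C([0,T];H^s)$ with $\gamma(0)=u_0$, there is a sequence $N_n\to\infty$
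such that the solutions with data $P_{N_n}u_0$ exist on $[0,T]$ and converge to
$\gamma$ in $C([0,T];H^s)$.
\end{corollary}

\smallbreak\noindent{\em Comments:}
The range in $(i)$ is optimal, since a limit of solutions in $C([0,T];L^2)$ has
constant mass. On $\T^2$ the change is abrupt: the defocusing equation is globally
well-posed in $H^s$ for every $s>0$ \cite{Bo93,HK}.

Taking $u_1$ with a large mean value in Corollary~\ref{cor:two} gives norm
inflation with infinite loss of regularity, at every datum and at any prescribed
times. Corollary~\ref{cor:generic} shows that no phase renormalization can make the
truncated solutions converge, because the moduli of their Fourier coefficients do
not converge. This contrasts with suitable Gaussian data, for which truncated
solutions converge almost surely below $L^2$ \cite{Bo96,DNY}.

For $d=1$, density fails in $H^s$ when $s>-1/2$, by the a priori bounds of Killip,
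Vi\c san and Zhang \cite{KVZ}. We do not know what happens for
$-4/5\le s\le-1/2$. Nor do we treat the higher powers considered in \cite{CK}: our
solutions have a large mass, whose effect on the low modes is then no longer a
mere phase rotation.

\smallbreak\noindent{\em Method of proof:}
Any smooth curve $\gamma$ solves \eqref{eq:ren} with an external force. For
$d\ge2$ we produce this force by high frequency waves. As in \cite{CDS12,CK}, three
such waves drive a low mode when the four frequencies form a rectangle. Three
difficulties arise on a time interval of fixed length.

First, the low mode reacts on the waves which drive it. We use $L$ rectangles
carrying amplitudes $L^{-1/3}$. The total force is then of order one, while the
reaction is $\O(L^{-1/3})$.

Second, the time frequencies of linear waves on $\T^d$ are integers, so that the
force would be periodic. We attach a second rectangle to one corner of the first,
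which shifts the time frequency by an arbitrary real number.

Third, for \eqref{eq:nls} the phase in \eqref{eq:gauge} must be compensated. This
requires a force of size $M$, and producing it in the above way would cost more
mass than $M$. We instead couple each low mode strongly to one high mode, in such a
way that the large terms form a Hermitian matrix with a kernel. The curve is then
followed inside this kernel, with forces that do not depend on $M$.

For $d=1$ there are no rectangles. We use exact finite gap solutions, whose Fourier
series contain terms of degree five in the amplitudes with low frequency both in
space and in time. Each such term is tuned to one term of $\gamma$.

\smallbreak\noindent{\em Related work:}
Instability below $L^2(\T)$ goes back to \cite{CCT}. After \cite{CK}, norm
inflation was extended in \cite{OW,Ki}, and to general data in \cite{Oh,BH}. Guo
and Oh \cite{GO} proved non-existence for \eqref{eq:nls} on $\T$. See \cite{QSZZ}
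for recent results on the sphere. The closest result in spirit is Christ's
construction \cite{Ch} of non-unique generalized solutions on $\T$. These are
limits of solutions of forced equations, whereas the $\psi_n$ above solve the
unforced equation exactly. The idea of replacing a force by high frequency
oscillations is used there, and earlier by Shnirelman \cite{Sh} for the Euler
equations. It also appears in control theory \cite{Sa}.

Our geometrical optics follows \cite{CDS10,CK}, and systems of rectangles were
introduced in \cite{CKSTT}. The resonant $5$-tuple used for $d=1$ is taken from
\cite{CK}. The Riemann--Hilbert description of finite gap solutions is classical,
see \cite{DIZ,KS}. Their actions are tuned to a resonance, for another purpose, in
\cite{Chen}.

\smallbreak\noindent{\em Organisation:}
Section~\ref{sec:gen} introduces the amplitude system, which is justified in
Section~\ref{sec:just}. In Section~\ref{sec:descr} we solve it with prescribed low
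modes. Section~\ref{sec:gap} provides the finite gap solutions.
Theorem~\ref{theo:main} and its corollaries are proved in Section~\ref{sec:proofs}.
In Sections~\ref{sec:gen}--\ref{sec:descr} we assume $d\ge2$, except in
Lemma~\ref{lem:stab}.

\section{Geometrical optics approximation: generalities}\label{sec:gen}

\subsection{Setup}
Put $e_\xi(t,x)=e^{i(\xi\cdot x-|\xi|^2t)}$. Then
\begin{equation}\label{eq:product}
 e_{\xi_1}\bar e_{\xi_2}e_{\xi_3}
 =e^{2i(\xi_1-\xi_2)\cdot(\xi_3-\xi_2)t}\,e_{\xi_1-\xi_2+\xi_3}.
\end{equation}
Hence $u=\sum_kz_k(t)e_k$ solves \eqref{eq:ren} if and only if
$i\dot z_k=G_k(t,z)$, where
\[
 G_k(t,z)=-\mu|z_k|^2z_k+\mu
 \sum_{\substack{k_1-k_2+k_3=k\\ k_2\ne k_1,\,k_3}}
 e^{2i(k_1-k_2)\cdot(k_3-k_2)t}z_{k_1}\bar z_{k_2}z_{k_3}.
\]
On bounded subsets of $\ell^1(\Z^d)$, the map $G(t,\cdot)$ is Lipschitz, uniformly
in $t$.

We add finitely many abstract indices, called \emph{nodes}, which stand for waves
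of very high frequency. A \emph{network} is a finite list of \emph{cells}
$(\alpha,j_1,j_2,j_3;m)$. In each cell $j_1,j_2,j_3$ are three new nodes and
$m\in\Z$. The \emph{anchor} $\alpha$ is an element of $\Z^d$ or a node of an
earlier cell. Let $\J$ be the disjoint union of $\Z^d$ and the set of nodes. For a
node $j$, set $G_j=-\mu|z_j|^2z_j$. The \emph{amplitude system} is
\begin{equation}\label{eq:amp}
 i\dot z_j=G_j(t,z)+\text{contributions of the cells containing }j,
 \qquad j\in\J,
\end{equation}
where the cell $(\alpha,1,2,3;m)$ contributes
\begin{equation}\label{eq:cell}
\begin{aligned}
 2\mu e^{2imt}z_1\bar z_2z_3&\ \text{ to } i\dot z_\alpha,&\qquad
 2\mu e^{-2imt}z_\alpha\bar z_3z_2&\ \text{ to } i\dot z_1,\\
 2\mu e^{2imt}z_1\bar z_\alpha z_3&\ \text{ to } i\dot z_2,&\qquad
 2\mu e^{-2imt}z_\alpha\bar z_1z_2&\ \text{ to } i\dot z_3 .
\end{aligned}
\end{equation}
This is a locally Lipschitz equation in $\ell^1(\J)$, and it conserves
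$\sum_j|z_j|^2$. By \eqref{eq:product}, the terms \eqref{eq:cell} are the
interactions between the consecutive vertices $\xi$, $\xi+a$, $\xi+a+b$, $\xi+b$ of
a parallelogram with $a\cdot b=m$.

\subsection{Choice of the frequencies}
The next lemma places one cell so that all the other interactions involving its
nodes oscillate rapidly.

\begin{lemma}\label{lem:place}
Let $X\subset\Z^d$ be finite, $\xi\in X$, $m\in\Z$ and $R>0$. There are
$a,b\in\Z^d$ with $a\cdot b=m$ and the following properties. The points $\xi+a$,
$\xi+a+b$, $\xi+b$ are distinct, lie outside $X$, and have norm at least $R$. If
$x,y,z$ belong to the union of $X$ and these points, are not all in $X$, and
$y\notin\{x,z\}$, then
\[
 |(x-y)\cdot(z-y)|\ge R,
\]
unless $x$ and $z$ are the two neighbours of $y$ in the parallelogram.
\end{lemma}

\begin{proof}
The new points will be arbitrarily large, so we may translate and assume $\xi=0$.
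Take $a=(A,A^2+1,A^3,\dots,A^d)$ with $A\in\N$ large. The entries of $a$ are
coprime. For each $\ell\in(X-X)\setminus\{0\}$ we have $|a\cdot\ell|\to\infty$ as
$A\to\infty$, and $\ell$ is not parallel to $a$ for large $A$.

Call the points of $X\cup\{a\}$ \emph{near}. Apart from $\pm a$, no difference of
two distinct near points is parallel to $a$. We can therefore choose
$b_1\in\Z^d\setminus\{0\}$ orthogonal to $a$ and to none of these other
differences. Choose $b_0\in\Z^d$ with $a\cdot b_0=m$, and put $b=b_0+tb_1$, where
the integer $t$ tends to infinity after $A$ has been fixed. Call $b$ and $a+b$
\emph{far}. Let $\Omega=(x-y)\cdot(z-y)$. Up to exchanging $x$ and $z$, there are
four cases.

If $x,y,z$ are near, one of them is $a$. Then $\Omega=|a|^2+\O(|a|)$, or
$\Omega=a\cdot\ell+\O(1)$ with $\ell\in(X-X)\setminus\{0\}$. Both are large.

If $y$ is far and $x,z$ are near, or conversely, then $\Omega$ grows like $t^2$.

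If $x$ is far and $y,z$ are near, then $\Omega$ grows like $t$ unless
$\{y,z\}=\{0,a\}$. In that case either $\Omega=|a|^2\pm m$, or $x$ and $z$ are the
neighbours of $y$.

Finally let $x$ and $y$ be far. If $z$ is far, then $\Omega=|a|^2$. If $z$ is near,
then $\Omega=a\cdot z-m$ for $y=b$, and $\Omega=m-a\cdot(z-a)$ for $y=a+b$. This is
large unless $z=0$, respectively $z=a$, and these are again the excluded cases.
\end{proof}

\section{Geometrical optics: justification of the approximation}\label{sec:just}

\subsection{Functional setting}
The space $W=\F L^{0,1}$ is a Banach algebra on which $e^{it\Delta}$ is an
isometry. It embeds into $\F L^{s,1}$ for $s\le0$. We use the following standard
fact, valid for all $d\ge1$.

\begin{lemma}\label{lem:stab}
Let $\lambda\in\R$, and let $v\in C([0,T];W)$ satisfy $\sup_t\|v(t)\|_W\le B$ and
\[
 v(t)=e^{it\Delta}v(0)
 -i\int_0^te^{i(t-\tau)\Delta}\big(\mu|v|^2v+\lambda v\big)d\tau+r(t).
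\]
Let $u_0\in C^\infty(\T^d)$ and $\delta=\|u_0-v(0)\|_W+\sup_t\|r(t)\|_W$. If
$\delta\le\delta_0(B,\lambda,T)$, then the solution of
$i\d_tu+\Delta u=\mu|u|^2u+\lambda u$ with datum $u_0$ exists and is smooth on
$[0,T]$, and $\sup_t\|u-v\|_W\le C(B,\lambda,T)\delta$.
\end{lemma}

\begin{proof}
Apply Gronwall's lemma to $\|u-v\|_W$ as long as this quantity is at most $1$.
Smoothness follows from the estimate
$\||u|^2u\|_{\F L^{\sigma,1}}\le C_\sigma\|u\|_W^2\|u\|_{\F L^{\sigma,1}}$ for
$\sigma\ge0$.
\end{proof}

\subsection{Error estimate}

\begin{proposition}\label{prop:just}
Let $z\in C^1([0,T];\ell^1(\J))$ solve \eqref{eq:amp}, with $z(0)$ finitely
supported, and let $M=\sum_j|z_j(0)|^2$. For all $s<0$ and $\eps>0$ there is a
smooth solution $u$ of \eqref{eq:ren} on $[0,T]$, of mass $M$, such that
\[
 \sup_{0\le t\le T}\Big\|u-\sum_{k\in\Z^d}z_ke_k\Big\|_{\F L^{s,1}}\le\eps .
\]
\end{proposition}

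\begin{proof}
Let $R$ be so large that the ball $\{|k|\le R\}$ contains the anchors lying in
$\Z^d$ and the support of $(z_k(0))_{k\in\Z^d}$. Put $\xi_k=k$ for $k\in\Z^d$.
Apply Lemma~\ref{lem:place} to the cells one after the other, $X$ being the union
of this ball and of the points already placed. This assigns a frequency $\xi_j$ to
each node. Set
\[
 u_{\rm app}=\sum_{j\in\J}z_j(t)e_{\xi_j}.
\]
Then $u_{\rm app}(0)$ is a trigonometric polynomial of mass $M$, and the norm of
$u_{\rm app}$ in $W$ is bounded independently of $R$.

Expand $|u_{\rm app}|^2u_{\rm app}$ as a sum over $(j_1,j_2,j_3)\in\J^3$. The
triples with $j_2\in\{j_1,j_3\}$ give $\sum_j(2M-|z_j|^2)z_je_{\xi_j}$. The other
triples in $(\Z^d)^3$ give the sums in the $G_k$. The triples of consecutive
vertices of a cell give \eqref{eq:cell}. Let $\mathcal T$ be the set of the
remaining triples, which does not depend on $R$. Then $u_{\rm app}$ satisfies the
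assumption of Lemma~\ref{lem:stab} with $\lambda=-2\mu M$ and
\[
 \sup_t\|r(t)\|_W\le\sum_{\mathcal T}\sup_t\Big|\int_0^t
 z_{j_1}\bar z_{j_2}z_{j_3}\,
 e^{2i(\xi_{j_1}-\xi_{j_2})\cdot(\xi_{j_3}-\xi_{j_2})\tau}d\tau\Big| .
\]
Fix a triple in $\mathcal T$. Once its entries in $\Z^d$ lie in the ball, the
scalar product in the exponent is at least $R$ in modulus. Integrating by parts, we
see that the corresponding term tends to $0$ as $R\to\infty$. The terms are
dominated by $\int_0^T|z_{j_1}z_{j_2}z_{j_3}|d\tau$, which is summable. Hence
$\sup_t\|r\|_W\to0$.

By Lemma~\ref{lem:stab}, the solution $u$ with datum $u_{\rm app}(0)$ satisfies
$\sup_t\|u-u_{\rm app}\|_W\to0$. It has mass $M$, so it solves \eqref{eq:ren}.
Finally, the nodes contribute $\O(R^s)$ to the norm of $u_{\rm app}$ in
$\F L^{s,1}$.
\end{proof}

\section{Description of the approximate solution}\label{sec:descr}

An \emph{exponential polynomial} is a finite sum of functions $Ae^{i\om t}$ with
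$A\in\C$ and $\om\in\R$. In this section we fix a finite nonempty set
$K\subset\Z^d$ and exponential polynomials $c_k$, $k\in K$. We put $c_k=0$ for
$k\notin K$, and
\begin{equation}\label{eq:F}
 F_k(t)=i\dot c_k-G_k(t,c),\qquad k\in\Z^d .
\end{equation}
The $F_k$ are exponential polynomials, and only finitely many are nonzero.

\subsection{Creation of a prescribed force}
Let $A\in\C$ and $\om\in\R$. Write $\om=2m-2\mu P^2$ with $m\in\Z$ and $0\le P<1$.
A \emph{unit} anchored at $\alpha$ consists of the two cells $(\alpha,1,2,3;m)$ and
$(1,4,5,6;0)$, with no other cell attached to its nodes, and with the data
\[
 z_1(0)=z_4(0)=\tfrac12\mu A\eta,\qquad z_2(0)=z_3(0)=\eta,\qquad
 z_5(0)=z_6(0)=P .
\]

\begin{lemma}\label{lem:unit}
Let $z$ solve \eqref{eq:amp} on $[0,t_*]\subset[0,T]$, with $|z_\alpha|\le B$. If
$0<\eta\le\eta_0$, then $z_1,\dots,z_6$ are bounded by $2$ on this interval, and
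\[
 \big|2\mu e^{2imt}z_1\bar z_2z_3-\eta^3Ae^{i\om t}\big|\le C\eta^4 .
\]
The constants $\eta_0$ and $C$ depend only on $A$, $B$ and $T$.
\end{lemma}

\begin{proof}
Given $z_\alpha(t)$, the amplitudes $z_1,\dots,z_6$ solve a closed system. Its
vector field is locally Lipschitz, uniformly in $m$ and in $|z_\alpha|\le B$. The
functions
\[
 z_1=z_4=\tfrac12\mu A\eta\,e^{-2i\mu P^2t},\qquad z_2=z_3=\eta,\qquad
 z_5=z_6=Pe^{i\mu P^2t}
\]
have the right initial values. They satisfy exactly
\[
 i\dot z_1=2\mu z_4\bar z_5z_6,\qquad i\dot z_4=2\mu z_1\bar z_6z_5,\qquad
 i\dot z_j=-\mu|z_j|^2z_j\quad(j=5,6).
\]
Every other term of the system contains at least two of the factors
$z_1,\dots,z_4$ or their conjugates, so it is $\O(\eta^2)$. By Gronwall's lemma,
the true solution differs from these functions by $\O(\eta^2)$. The estimate
follows.
\end{proof}

Let $f$ be an exponential polynomial and $L\in\N$. For each term $Ae^{i\om t}$ of
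$f$, attach $L$ units to $\alpha$, with $\eta=L^{-1/3}$. We call this a
\emph{source} for $f$ at $\alpha$. As long as $|z_\alpha|\le B$, it contributes
\begin{equation}\label{eq:source}
 f(t)+\O(L^{-1/3})
\end{equation}
to $i\dot z_\alpha$. If $f$ is multiplied by $e^{2i\ell t}$ with $\ell\in\Z$, only
the integers $m$ change. \emph{Neither the mass of the source nor the constant in
\eqref{eq:source} depends on $\ell$.}

\subsection{The renormalized equation}

\begin{proposition}\label{prop:ren}
For every $\eps>0$ there are a network and a solution $z$ of \eqref{eq:amp} on
$[0,T]$, with $z(0)$ finitely supported, such that
$\sup_t\sum_{k\in\Z^d}|z_k-c_k|\le\eps$.
\end{proposition}

\begin{proof}
Take $z_k(0)=c_k(0)$, and attach a source for $F_k$ at each $k$ with $F_k\ne0$. As
long as $\sum_k|z_k-c_k|\le1$, we have in $\ell^1(\Z^d)$
\[
 i\dot z_k=G_k(t,z)+F_k+\O(L^{-1/3}).
\]
By \eqref{eq:F} and Gronwall's lemma, $\sum_k|z_k-c_k|\le CL^{-1/3}$ with $C$
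independent of $L$. For large $L$, this bound and Lemma~\ref{lem:unit} allow us to
continue the solution up to time $T$.
\end{proof}

\subsection{The original equation}

\begin{proposition}\label{prop:orig}
For every $\eps>0$ there are a network and a solution $z$ of \eqref{eq:amp} on
$[0,T]$, with $z(0)$ finitely supported, such that
\[
 \sup_t\sum_{k\in\Z^d}|e^{-2i\mu Mt}z_k-c_k|\le\eps,\qquad
 M=\sum_{j\in\J}|z_j(0)|^2 .
\]
\end{proposition}

\begin{proof}
\emph{The network.} Let $n=2\#K+1$, let $Q$ be a large multiple of $n$, and put
\[
 \lambda=2\mu nQ\in2\Z,\qquad m=\mu(nQ-Q/n)\in\Z .
\]
Take $z_k(0)=c_k(0)$. Attach to each $k\in K$ a cell with this value of $m$. Denote
the amplitudes of its first, second and third nodes by $b_k,p_k,r_k$, and take
\[
 b_k(0)=-nc_k(0),\qquad p_k(0)=r_k(0)=\sqrt Q .
\]
Attach a source for $e^{i\lambda t}F_k$ at each $k$ with $F_k\ne0$. At the node
carrying $b_k$, attach a source for $e^{i(\lambda-2m)t}H_k$, where
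\[
 H_k=-n\big(i\dot c_k+\mu n^2|c_k|^2c_k\big).
\]
The mass used so far is $(n-1)Q+M_1(L)$, where $M_1(L)$ does not depend on $Q$.
Assume $Q\ge M_1(L)$, and add a last cell, anchored at $0$, with data
$(\sqrt{Q-M_1(L)},0,0)$. By \eqref{eq:cell} its last two amplitudes stay zero, so
it acts on nothing else. Now $M=nQ$ and $\lambda=2\mu M$.

\emph{Change of unknowns.} Put $Z_k=e^{-i\lambda t}z_k$ for $k\in\Z^d$. Let
$k\in K$, and drop the index $k$ from the other quantities. By \eqref{eq:cell},
$|p|^2+|r|^2=2Q$. We define $D,g,\vartheta,B,E$ by
\begin{gather*}
 |r|^2=Q+D,\qquad g=2\sqrt{Q^2-D^2},\qquad 2r\bar p=ge^{i\vartheta},\\
 B=e^{i(2m-\lambda)t+i\vartheta}b,\qquad E=|B|^2-D,
\end{gather*}
with $\vartheta$ continuous and $\vartheta(0)=0$. Let $\delta=L^{-1/3}$. As long as
$Z,B,E$ stay in a fixed bounded set, and for $Q$ large, \eqref{eq:cell} and
\eqref{eq:source} give
\begin{align*}
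 i\dot Z_k&=\lambda Z_k+\mu gB+G_k(t,Z)+F_k+\O(\delta),\\
 i\dot B&=(\lambda-2m-\dot\vartheta)B+\mu gZ_k-\mu|B|^2B
   +e^{i\vartheta}H+\O(\delta),\\
 \dot D&=2\mu g\im(Z_k\bar B),\\
 \dot\vartheta&=2\mu D+\frac{2\mu gD}{Q^2-D^2}\re(Z_k\bar B).
\end{align*}
For $k\notin K$, the first equation holds without the term $\mu gB$. We have
$g=2Q+\O(1/Q)$ and $\lambda-2m=2\mu Q/n$. Moreover the term of size $Q$ in
$\dot D$ cancels against the one in $\frac d{dt}|B|^2$. Therefore, up to errors
$\O(\delta+1/Q)$,
\begin{equation}\label{eq:reduced}
\begin{aligned}
 i\frac d{dt}\begin{pmatrix}Z_k\\B\end{pmatrix}
 &=2\mu Q\begin{pmatrix}n&1\\1&1/n\end{pmatrix}
   \begin{pmatrix}Z_k\\B\end{pmatrix}
 +\begin{pmatrix}G_k(t,Z)+F_k\\
   -\mu(3|B|^2-2E)B+e^{i\vartheta}H\end{pmatrix},\\
 \dot\vartheta&=2\mu(|B|^2-E),\qquad
 \dot E=2\im\big(\bar Be^{i\vartheta}H\big)
\end{aligned}
\end{equation}
for $k\in K$, and $i\dot Z_k=\lambda Z_k+G_k(t,Z)+F_k$ for $k\notin K$.

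\emph{Comparison.} The matrix in \eqref{eq:reduced} annihilates $(1,-n)$. In view
of the definitions of $F_k$ and $H_k$, the functions
\begin{equation}\label{eq:ref}
 Z_k=c_k,\qquad B_k=-nc_k,\qquad\vartheta_k=0,\qquad E_k=n^2|c_k|^2
\end{equation}
solve the system without errors, and they have the right initial values. The linear
terms of size $Q$ are Hermitian. They generate isometries for the norm
\[
 \sum_{k\notin K}|Z_k|+\sum_{k\in K}
 \Big(\big(|Z_k|^2+|B_k|^2\big)^{1/2}+|\vartheta_k|+|E_k|\Big).
\]
The other terms are locally Lipschitz and do not depend on $Q$ or $L$. By Duhamel's
formula and Gronwall's lemma, the distance from the true solution to \eqref{eq:ref}
is at most $C(\delta+1/Q)$ as long as it is at most $1$. Here $C$ is independent of
$Q$ and $L$. We choose $L$ large, and then $Q$ large. The solution then exists on
$[0,T]$ and satisfies the required bound.
\end{proof}

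\section{Finite gap solutions with small gaps}\label{sec:gap}

In this section $d=1$ and $\mu=1$. We need finite gap solutions to depend
analytically on their wave numbers and amplitudes, including at resonant wave
numbers. For distinct real numbers $\xi_1,\dots,\xi_5$, put
\[
 \Theta(\xi)=\frac14\sum
 \frac1{(\xi_{j_1}-\xi_{j_2})(\xi_{j_2}-\xi_{j_3})
        (\xi_{j_3}-\xi_{j_4})(\xi_{j_4}-\xi_{j_5})},
\]
where $(j_1,j_3,j_5)$ runs over the permutations of $(1,3,5)$, and $(j_2,j_4)$ over
those of $(2,4)$.

\begin{proposition}\label{prop:gap}
Let $\xi^0\in\R^\nu$ have distinct entries. There are real analytic functions
$\Phi(\xi,a)\in\C$ and $\om(\xi,I)\in\R^\nu$, defined for $\xi$ near $\xi^0$ and
small $a\in\C^\nu$, $I\in\R^\nu$, such that
\[
 \psi(t,x)=\Phi\Big(\xi,\big(a_je^{i(\xi_jx-\om_jt)}\big)_j\Big),\qquad
 \om=\om(\xi,I),\quad I_j=|a_j|^2,
\]
solves \eqref{eq:nls} on $\R\times\R$. They have the following properties.\\
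$(i)$ $\Phi(\xi,e^{i\theta}a)=e^{i\theta}\Phi(\xi,a)$, and
$\Phi=\sum_ja_j+\O(|a|^3)$.\\
$(ii)$ For five distinct indices, say $1,\dots,5$, the Taylor coefficient of
$a_1\bar a_2a_3\bar a_4a_5$ in $\Phi$ is $\Theta(\xi_1,\dots,\xi_5)$.\\
$(iii)$ $\om_j=\xi_j^2+2\sum_lI_l-I_j+\O(|I|^2)$.
\end{proposition}

\begin{proof}
Fix disjoint closed discs $D_j$ centred at $-\xi_j^0/2$. Let $\Pi_j^+$ and
$\Pi_j^-$ be the projections of Laurent series on $\d D_j$ onto the nonnegative and
the negative powers. For $\tau_j\in\R$ near the centre of $D_j$ and $z_j\in\C$
small, put
\[
 \Gamma_j=[\tau_j-|z_j|,\tau_j+|z_j|],\qquad
 \rho_j(\zeta)=\sqrt{(\zeta-\tau_j)^2-|z_j|^2},\qquad
 w_j=\zeta-\tau_j+\rho_j,
\]
where $\rho_j$ is holomorphic off $\Gamma_j$ and $\rho_j\sim\zeta$ at infinity.
Subscripts $\pm$ denote boundary values on $\Gamma_j$, and
$\sigma_3=\operatorname{diag}(1,-1)$.

\emph{Step 1: the matrix function.} Let
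\[
 Z_j=\begin{pmatrix}0&z_j\\\bar z_j&0\end{pmatrix},\qquad
 Y_j=\big(1-|z_j|^2w_j^{-2}\big)^{-1/2}\big(\Id+w_j^{-1}Z_j\big).
\]
This matrix is holomorphic off $\Gamma_j$ and has determinant $1$. At the endpoints
of $\Gamma_j$ it has at most inverse fourth root singularities. From
$w_{j,+}w_{j,-}=|z_j|^2$ one gets
\begin{equation}\label{eq:jump}
 Y_{j,+}=\pm i\,Y_{j,-}Z_j/|z_j|,
\end{equation}
with a fixed sign. On $\d D_j$, the matrix $Y_j$ is analytic in
$(\tau_j,z_j,\bar z_j)$, and
$Y_j=\Id+Z_j/(2(\zeta-\tau_j))+\O(|z_j|^2)$.

We look for $Y=\Id+\sum_lE_l$, with $E_l$ holomorphic outside $D_l$ and vanishing
at infinity, such that $YY_j^{-1}$ extends holomorphically to $D_j$ for every $j$.
This amounts to
\begin{equation}\label{eq:E}
 E_j=\Pi_j^-\Big[\Big(\Id+\sum_lE_l\Big)\big(\Id-Y_j^{-1}\big)\Big].
\end{equation}
For small $z$, this linear system is solved by a Neumann series in $L^2$ of the
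circles. The solution is unique and analytic in $(\tau,z,\bar z)$. It extends off
the segments $\Gamma_j$, with the jumps \eqref{eq:jump} and the same singularities
as the $Y_j$. By Liouville's theorem, $\det Y=1$.

Write $Y=\Id+Y^{(1)}/\zeta+\O(\zeta^{-2})$ and $U=2iY^{(1)}_{12}$. By uniqueness,
$Y$ inherits the symmetries of the $Y_j$. Hence
$Y^{(1)}_{21}=\overline{Y^{(1)}_{12}}$, and replacing $z$ by $e^{i\theta}z$
multiplies $U$ by $e^{i\theta}$. Iterating \eqref{eq:E}, we find that the Taylor
terms of $Y^{(1)}$ in which no index occurs twice are
\begin{equation}\label{eq:chain}
 \sum_{r\ge1}\ \sum_{j_1,\dots,j_r\text{ distinct}}
 \frac{2^{-r}Z_{j_1}\cdots Z_{j_r}}
 {(\tau_{j_2}-\tau_{j_1})\cdots(\tau_{j_r}-\tau_{j_{r-1}})}.
\end{equation}

\emph{Step 2: the phases.} For $h$ holomorphic near $D_j$, set
\[
 [h]_j=\frac1{2\pi i}\oint_{\d D_j}\frac h{\rho_j}\,d\zeta,\qquad
 T_jh=-\rho_j\,\Pi_j^-\Big(\frac{h-[h]_j}{\rho_j}\Big).
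\]
Since $[1]_j=1$, we have $T_jh=\O(1/\zeta)$ at infinity. Also
$h+T_jh=[h]_j+\rho_j\Pi_j^+((h-[h]_j)/\rho_j)$. So $h+T_jh$ extends boundedly to
$D_j\setminus\Gamma_j$, and its two boundary values on $\Gamma_j$ add up to
$2[h]_j$. The operator $T_j$ is analytic in $(\tau_j,|z_j|^2)$ and vanishes for
$z_j=0$. For $h=\zeta$ and for $h=2\zeta^2$, we can thus solve
$f_j=T_j(h+\sum_{l\ne j}f_l)$ by a Neumann series. The sums $h+\sum_jf_j$ are
functions
\[
 g_1=\zeta+\O(1/\zeta),\qquad g_2=2\zeta^2+\O(1/\zeta),
\]
holomorphic off the segments and bounded near them, such that on $\Gamma_j$
\[
 g_{1,+}+g_{1,-}=-\xi_j,\qquad g_{2,+}+g_{2,-}=\om_j .
\]
The constants $\xi_j,\om_j$ so defined are real, by conjugation symmetry, and
analytic in $\tau$ and $(|z_l|^2)_l$. For $z=0$ they equal $-2\tau_j$ and
$4\tau_j^2$. By the inverse function theorem, we may use $\xi$ as a parameter in
place of $\tau$.

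\emph{Step 3: the equation.} Replace $z_j$ by $z_je^{i(\xi_jx-\om_jt)}$ in $Y$, and
put $\Psi=Ye^{-i(g_1x+g_2t)\sigma_3}$. By \eqref{eq:jump} and Step 2, the jumps of
$\Psi$ do not depend on $(t,x)$. So $\Psi_x\Psi^{-1}$ and $\Psi_t\Psi^{-1}$ have no
jumps. Their singularities at the endpoints are at most inverse square roots, hence
removable. They are therefore the polynomial parts of $-i\zeta S$ and
$-2i\zeta^2S$, where
\[
 S=Y\sigma_3Y^{-1}=\sigma_3+S_1/\zeta+S_2/\zeta^2+\cdots .
\]
Here $S_1=[Y^{(1)},\sigma_3]=iV$, with
$V=\left(\begin{smallmatrix}0&U\\\bar U&0\end{smallmatrix}\right)$. The identities
$S_x=[-i\zeta\sigma_3+V,S]$ and $S^2=\Id$ give $S_2=\frac12(V^2+V_x)\sigma_3$. Thus
\[
 \Psi_x=(-i\zeta\sigma_3+V)\Psi,\qquad
 \Psi_t=\big(-2i\zeta^2\sigma_3+2\zeta V-i(V^2+V_x)\sigma_3\big)\Psi .
\]
The compatibility condition is $iU_t+U_{xx}=2|U|^2U$, so $\psi=\sqrt2\,U$ solves
\eqref{eq:nls}.

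Put $a=i\sqrt2\,z$. Items $(i)$ and $(ii)$ follow from Step 1 and \eqref{eq:chain},
since $\tau=-\xi/2+\O(|I|)$. As $a$ is arbitrary, \eqref{eq:nls} is an identity
between power series in $(a,\bar a)$. Comparing the coefficients of $|a_l|^2a_j$
gives $(iii)$.
\end{proof}

\section{Proof of Theorem~\ref{theo:main}}\label{sec:proofs}

\subsection{Reduction}
Since $p<\infty$, we have $P_N\gamma\to\gamma$ in $C([0,T];\F L^{s,p})$. By the
Stone--Weierstrass theorem, exponential polynomials are dense in $C([0,T])$. We may
therefore assume that
\begin{equation}\label{eq:elem}
 \gamma(t,x)=\sum_{l=1}^LA_le^{i(k_l\cdot x-\beta_lt)},\qquad
 A_l\ne0,\quad k_l\in\Z^d,\quad\beta_l\in\R .
\end{equation}
It suffices to approximate $\gamma$ in $C([0,T];\F L^{s,1})$, the norm of which is
stronger. By Lemma~\ref{lem:stab} and \eqref{eq:gauge}, the smooth data obtained
can then be replaced by trigonometric polynomials.

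\subsection{The multidimensional case}
Write $\gamma=\sum_{k\in K}c_k(t)e_k$, where the $c_k$ are exponential polynomials.
For \eqref{eq:ren}, combine Propositions~\ref{prop:ren} and \ref{prop:just}. For
\eqref{eq:nls}, combine Propositions~\ref{prop:orig} and \ref{prop:just} with
\eqref{eq:gauge}. This proves the theorem in case $(i)$.

\subsection{The one-dimensional case}
\emph{Wave numbers.} Let $\epsilon=(1,-1,1,-1,1)$, and consider the cone
\[
 \mathcal C=\Big\{\xi\in\R^5;\ \sum_j\epsilon_j\xi_j=0,\
 \sum_j\epsilon_j\xi_j^2=0\Big\}.
\]
It contains the point $(2,-1,-2,4,3)$ from \cite{CK}, at which a direct computation
gives $\Theta=-25/144\ne0$. The cone is a nondegenerate quadric of signature
$(2,2)$ in the hyperplane $\epsilon\cdot\xi=0$. So the only linear forms that
vanish on an open piece of $\mathcal C$ are the multiples of $\epsilon$.

By Baire's theorem, we can choose $\xi^0=(\xi^0_{l,j})\in\mathcal C^L$ with the
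following properties. Each block $\xi_l^0$ satisfies $\Theta(\xi^0_l)\ne0$. The
only linear relations with integer coefficients between the $5L$ entries of $\xi^0$
are the sums of multiples of the relations $\epsilon\cdot\xi_l^0=0$. In particular
these entries are distinct. Choose also $\alpha^0\in\C^{5L}$ such that
\[
 \Theta(\xi_l^0)\,\alpha^0_{l,1}\bar\alpha^0_{l,2}\alpha^0_{l,3}
 \bar\alpha^0_{l,4}\alpha^0_{l,5}=A_l,\qquad 1\le l\le L .
\]

\emph{Scaling.} Let $N\to\infty$. Consider $n\in\Z^{5L}$ and $\alpha\in\C^{5L}$
with
\begin{equation}\label{eq:n}
 n/N\to\xi^0,\qquad \epsilon\cdot n_l=k_l,\qquad\alpha\to\alpha^0 .
\end{equation}
Apply Proposition~\ref{prop:gap} with $\xi=n/N$ and $a=N^{-1/5}\alpha$. By the
scaling invariance of \eqref{eq:nls},
\[
 \psi_N(t,x)=N\Phi\Big(\frac nN,
 \big(N^{-1/5}\alpha_{l,j}e^{i(n_{l,j}x-N^2\om_{l,j}t)}\big)_{l,j}\Big)
\]
is a smooth solution on $\R\times\T$.

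Expand $\Phi$ in its Taylor series, which converges absolutely. By
Proposition~\ref{prop:gap}$(i)$, each monomial has one more factor $a$ than
factors $\bar a$. The monomials of degree at least $7$ contribute $\O(N^{-2/5})$ in
$W$. Among those of degree at most $5$, the choice of $\xi^0$ ensures that only the
$L$ monomials $a_{l,1}\bar a_{l,2}a_{l,3}\bar a_{l,4}a_{l,5}$ have a frequency
$o(N)$. The others have a frequency of order $N$ and an amplitude $\O(N^{4/5})$.
They contribute $\O(N^{4/5+s})=o(1)$ in $\F L^{s,1}$. By
Proposition~\ref{prop:gap}$(ii)$, uniformly in $t\in\R$,
\begin{equation}\label{eq:main1d}
 \psi_N=\sum_{l=1}^LA_le^{i(k_lx-\Omega_lt)}+o(1)\quad\text{in }\F L^{s,1},
 \qquad\Omega_l=N^2\sum_j\epsilon_j\om_{l,j}.
\end{equation}

\emph{Time frequencies.} It remains to arrange that $\Omega_l=\beta_l$ for
\eqref{eq:nls}. For \eqref{eq:ren} we need, by \eqref{eq:gauge}, that
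$\Omega_l-2M(\psi_N)=\beta_l$. Put $\kappa=2$ in the first case and $\kappa=0$ in
the second. We have $M(\psi_N)=N^{8/5}(|\alpha|^2+o(1))$. By
Proposition~\ref{prop:gap}$(iii)$ and $\sum_j\epsilon_j=1$, the conditions take the
form
\begin{equation}\label{eq:tune}
 N^{-8/5}\sum_j\epsilon_jn_{l,j}^2+\kappa|\alpha|^2
 -\sum_j\epsilon_j|\alpha_{l,j}|^2=o(1),\qquad1\le l\le L .
\end{equation}
The right-hand side stands for a continuous function of $\alpha$, which tends to
$0$ uniformly near $\alpha^0$.

First choose $n=N\xi^0+\O(1)$ with $\epsilon\cdot n_l=k_l$. Then
$\sum_j\epsilon_jn_{l,j}^2=\O(N)$. Adding an integer $h_l$ to both $n_{l,1}$ and
$n_{l,2}$ preserves $\epsilon\cdot n_l$, and changes this sum by
$2h_l(n_{l,1}-n_{l,2})$. With suitable $h_l=\O(N^{3/5})$, the left-hand side of
\eqref{eq:tune} at $\alpha=\alpha^0$ is therefore $\O(N^{-3/5})$.

Now let $|\alpha_{l,1}|^2=|\alpha^0_{l,1}|^2+y_l$, keeping the arguments and the
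other entries of $\alpha^0$. The conditions become
\[
 \kappa\sum_{l'}y_{l'}-y_l=o(1),\qquad1\le l\le L .
\]
The linear map on the left has the eigenvalues $-1$ and $\kappa L-1\ne0$. By
Brouwer's theorem there is an exact solution $y$, and it tends to $0$ as
$N\to\infty$. So \eqref{eq:n} holds, and \eqref{eq:main1d} proves the theorem in
case $(ii)$.

\subsection{Proof of the corollaries}
For Corollary~\ref{cor:two}, apply the theorem to a segment joining $u_0$ to $u_1$.
A continuous function $\mathcal E$ which is nonincreasing along solutions then
satisfies $\mathcal E(u_1)\le\mathcal E(u_0)$ for all $u_0,u_1$, so it is constant.

For Corollary~\ref{cor:generic}, let $T,n$ be positive integers, and let $\gamma$
belong to a countable dense subset of $C([0,T];H^s)$. Let
$\mathcal U(T,n,\gamma)$ be the set of $u_0\in H^s$ satisfying one of the following
two conditions:
\begin{itemize}
\item $\|u_0-\gamma(0)\|_{H^s}>1/n$;
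\item for some $N\ge n$, the solution with datum $P_Nu_0$ exists on $[0,T]$ and
lies at distance less than $3/n$ from $\gamma$.
\end{itemize}
This set is open, by Lemma~\ref{lem:stab} and \eqref{eq:gauge}. To see that it is
dense, let $\|u_0-\gamma(0)\|_{H^s}\le1/n$, and apply the theorem to the curve
$\gamma+u_0-\gamma(0)$. We get trigonometric polynomials, arbitrarily close to
$u_0$, whose solutions lie within $2/n$ of $\gamma$. They are fixed by $P_N$ for
large $N$, so they belong to $\mathcal U(T,n,\gamma)$.

Let $u_0$ belong to the intersection of all these sets, which is a dense
$G_\delta$. Let $\gamma'$ be a continuous curve with $\gamma'(0)=u_0$, extended to
an interval $[0,T]$ with $T\in\N$. Choose $\gamma$ in the countable set within
$1/n$ of $\gamma'$. The first condition fails, so the second gives $N_n\ge n$ such
that the solution with datum $P_{N_n}u_0$ lies within $4/n$ of $\gamma'$. \qed

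\begin{thebibliography}{99}

\bibitem{BH} D. G. Bhimani and S. Haque, \emph{Strong ill-posedness for fractional
Hartree and cubic NLS equations}, J. Funct. Anal. 285 (2023).

\bibitem{Bo93} J. Bourgain, \emph{Fourier transform restriction phenomena for
certain lattice subsets and applications to nonlinear evolution equations. I},
Geom. Funct. Anal. 3 (1993).

\bibitem{Bo96} J. Bourgain, \emph{Invariant measures for the 2D-defocusing
nonlinear Schr\"odinger equation}, Comm. Math. Phys. 176 (1996).

\bibitem{CDS10} R. Carles, E. Dumas and C. Sparber, \emph{Multiphase weakly
nonlinear geometric optics for Schr\"odinger equations}, SIAM J. Math. Anal. 42
(2010).

\bibitem{CDS12} R. Carles, E. Dumas and C. Sparber, \emph{Geometric optics and
instability for NLS and Davey--Stewartson models}, J. Eur. Math. Soc. 14 (2012).

\bibitem{CK} R. Carles and T. Kappeler, \emph{Norm-inflation with infinite loss of
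regularity for periodic NLS equations in negative Sobolev spaces}, Bull. Soc. Math.
France 145 (2017).

\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear
Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear
Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CCT} M. Christ, J. Colliander and T. Tao, \emph{Instability of the
periodic nonlinear Schr\"odinger equation}, arXiv:math/0311227.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao,
\emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear
Schr\"odinger equation}, Invent. Math. 181 (2010).

\bibitem{DIZ} P. Deift, A. Its and X. Zhou, \emph{A Riemann--Hilbert approach to
asymptotic problems arising in the theory of random matrix models, and also in the
theory of integrable statistical mechanics}, Ann. of Math. 146 (1997).

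\bibitem{DNY} Y. Deng, A. Nahmod and H. Yue, \emph{Random tensors, propagation of
randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{GO} Z. Guo and T. Oh, \emph{Non-existence of solutions for the periodic
cubic NLS below $L^2$}, Int. Math. Res. Not. (2018).

\bibitem{HK} S. Herr and B. Kwak, \emph{Global well-posedness of the cubic
nonlinear Schr\"odinger equation on $\T^2$}, Invent. Math. (2026).

\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity
conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

\bibitem{Ki} N. Kishimoto, \emph{A remark on norm inflation for nonlinear
Schr\"odinger equations}, Commun. Pure Appl. Anal. 18 (2019).

\bibitem{KS} V. Kotlyarov and D. Shepelsky, \emph{Planar unimodular Baker--Akhiezer
function for the nonlinear Schr\"odinger equation}, Ann. Math. Sci. Appl. 2 (2017).

\bibitem{Oh} T. Oh, \emph{A remark on norm inflation with general initial data for
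the cubic nonlinear Schr\"odinger equations in negative Sobolev spaces}, Funkcial.
Ekvac. 60 (2017).

\bibitem{OW} T. Oh and Y. Wang, \emph{On the ill-posedness of the cubic nonlinear
Schr\"odinger equation on the circle}, arXiv:1508.00827.

\bibitem{QSZZ} S. Qian, Y. Song, R. Zhang and J. Zheng, \emph{Generic ill-posedness
for Schr\"odinger equation with power-type nonlinearity on $\mathbb S^2$},
arXiv:2606.31215.

\bibitem{Sa} A. Sarychev, \emph{Controllability of the cubic Schroedinger equation
via a low-dimensional source term}, Math. Control Relat. Fields 2 (2012).

\bibitem{Sh} A. Shnirelman, \emph{On the nonuniqueness of weak solution of the
Euler equation}, Comm. Pure Appl. Math. 50 (1997).

\end{thebibliography}

\end{document}
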